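\documentclass[reqno,11pt,a4paper]{amsart}
\usepackage{a4wide,amssymb,mathrsfs,mathtools}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bbE}{\mathbb E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\sE}{\mathscr E}
\newcommand{\sJ}{\mathscr J}
\newcommand{\sB}{\mathsf B}
\newcommand{\sD}{\mathsf D}
\newcommand{\sL}{\mathsf L}
\newcommand{\sP}{\mathsf P}
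\newcommand{\sW}{\mathsf W}
\newcommand{\sn}{\mathsf n}
\newcommand{\sm}{\mathsf m}
\newcommand{\bu}{\mathbf u}
\newcommand{\bx}{\mathbf x}
\newcommand{\one}{\mathbf 1}
\newcommand{\De}{\mathrm d}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\pen}{\operatorname{pen}}

\begin{document}

\title[Sharp asymptotics for bulk deviations]{Sharp asymptotics for bulk deviations of the simple random walk on $\Z^d$, $d\geq3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the probability that a non-decreasing local function of the occupation times of the simple random walk on $\Z^d$, $d\ge3$, has an average above a fixed level in a domain of size $N$. Chiarini and Nitzschner bounded its logarithm from below up to an error $o(N^{d-2})$, matching an upper bound of Sznitman for bounded functions. Under the hypotheses of their lower bound, we obtain two-sided asymptotics beyond this order. For $d=3$ we determine the probability itself up to a factor $1+o(1)$, without assuming that the minimizers of the underlying variational problem are unique or non-degenerate. For the event that the walk covers a given fraction of a cube, the prefactor is an explicit constant involving a Carleman--Fredholm determinant. For $d\ge4$ we identify the second term of the logarithm, which is of order $N^{d-3}$.
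\end{abstract}

\maketitle

\section{Introduction}

This article is devoted to precise asymptotics for bulk deviations of the continuous-time simple random walk on $\Z^d$, $d\ge3$. The basic example of such a deviation is the event that the walk visits a fixed fraction of the sites of a large box. We find an asymptotic equivalent for the probability of these events when $d=3$, and a two-term expansion of its logarithm when $d\ge4$.

Bulk deviations were introduced by Sznitman~\cite{Sz}, following the large deviation principle of Li and Sznitman~\cite{LS} for the occupation-time profile of random interlacements. For bounded local functions, \cite{Sz} gives the exponential rate for random interlacements and an upper bound for the walk. The corresponding lower bound for the walk is the main theorem of Chiarini and Nitzschner~\cite{CN}, whose proof uses the tilted walks of Li~\cite{Li}. Non-asymptotic estimates for covering events are due to Asselah and Schapira~\cite{AS}. These results concern the leading order of the logarithm of the probability. Estimates up to a factor $1+o(1)$ are classical for smooth functionals of sums of independent vectors, or of the empirical measure of a fixed ergodic process, see~\cite{Bo,KT,BDT}. They do not apply here, since the process depends on $N$ and the functional is a possibly discontinuous function of the microscopic configuration.

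\smallskip
We work in the setting of~\cite{CN}. Let $P_y$ be the law of the walk $(X_t)_{t\ge0}$ with unit jump rate started at $y$, and let $L=(L_x)_{x\in\Z^d}$ be its field of total occupation times. Let $D\subseteq\R^d$ be the closure of a smooth bounded domain, or of an open sup-norm ball, containing the origin, and put $D_N=(ND)\cap\Z^d$. Fix a closed sup-norm ball $B=B(0,\mathfrak r)\subseteq\Z^d$ and a measurable function $F:[0,\infty)^B\to[0,\infty)$ such that
\begin{equation}\label{eq:F}
F(0)=0,\quad F\not\equiv0,\quad F\text{ is non-decreasing},\quad F(\ell+\ell')\le F(\ell)+C(1+|\ell'|_1).
\end{equation}
This is Assumption~3.1 of~\cite{CN}. Write $\tau_z\ell=(\ell_{z+x})_{x\in B}$ and $\vartheta(u)=\bbE[F(\tau_0\cL^u)]$, where $\cL^u$ is the occupation-time field of random interlacements at level $u$. For $0<\nu<\sup\vartheta$, the event of interest is
\[
\cA_N=\Big\{\sum_{z\in D_N}F(\tau_zL)>\nu|D_N|\Big\}.
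\]
For $\phi$ in the homogeneous Sobolev space $D^{1,2}(\R^d)$, set
\begin{equation}\label{eq:I}
\sE(\phi)=\frac1{2d}\int_{\R^d}|\nabla\phi|^2,\qquad
\Gamma(\phi)=\int_D\big(\vartheta(\phi^2)-\nu\big),\qquad
I=\min\{\sE(\phi):\Gamma(\phi)\ge0\}.
\end{equation}
Theorem~6.1 of~\cite{CN} states that $\log P_y[\cA_N]\ge-IN^{d-2}+o(N^{d-2})$. The reverse inequality for bounded $F$ is~\cite[Corollary~5.11]{Sz}.

Our results involve the set $\cM$ of non-negative minimizers in~\eqref{eq:I}, their Lagrange multipliers $\lambda_\varphi=I/\int_D\vartheta'(\varphi^2)\varphi^2$, and the quantity
\begin{equation}\label{eq:Sigma}
\Sigma_N(\varphi)=\frac1{N^2}\sum_{z\in D_N}\Big(\sum_{x\in B}\vartheta_x\Big(\varphi^2\Big(\frac{z+x}N\Big)\Big)-\nu\Big).
\end{equation}
Here $\vartheta=\sum_{x\in B}\vartheta_x$ is an explicit decomposition given in~\eqref{eq:thetax}, which has a single term when $\mathfrak r=0$. The sum~\eqref{eq:Sigma} is a boundary effect of size $O(N^{d-3})$. We show in Theorem~\ref{thm:high} that for $d\ge4$,
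\begin{equation}\label{eq:introhigh}
\log P_y[\cA_N]=-IN^{d-2}+\max_{\varphi\in\cM}\lambda_\varphi\Sigma_N(\varphi)+o(N^{d-3}).
\end{equation}
For $d=3$, we show in Theorem~\ref{thm:three} that there are a rational $\alpha\ge0$, an integer $\varkappa\ge0$ and a finite non-zero measure $\varpi$ on $\cM$ such that
\begin{equation}\label{eq:introthree}
P_y[\cA_N]\sim N^\alpha(\log N)^\varkappa\,e^{-IN}\int_\cM e^{\lambda_\varphi\Sigma_N(\varphi)}\,\varpi(\De\varphi).
\end{equation}
Both statements hold for all $F$, $D$, $\nu$ and $y$ as above.

When $\vartheta$ is concave, $\cM$ consists of one function $\varphi$, one has $\alpha=\varkappa=0$, and the mass of $\varpi$ is explicit. Let $\cG$ be the Green operator of $-\frac1{2d}\Delta$ on $\R^d$ and, for $d=3$, put
\begin{equation}\label{eq:vw}
v=\lambda_\varphi\vartheta'(\varphi^2)\one_D,\qquad
w=2\lambda_\varphi\vartheta''(\varphi^2)\varphi^2\one_D,\qquad
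\wh\cG=\sum_{r\ge0}\Big((\cG v)^r\cG-\frac{\varphi\otimes\varphi}I\Big).
\end{equation}
The kernel $\gamma=\wh\cG-\cG$ is continuous, and the mass of $\varpi$ equals
\begin{equation}\label{eq:C}
\cC=\frac{\varphi(0)\int v\varphi}{I}\,
\exp\Big(\frac12\int w(x)\gamma(x,x)\,\De x\Big)\,{\det}_2(1-\wh\cG w)^{-1/2},
\end{equation}
where ${\det}_2$ is the Carleman--Fredholm determinant on $L^2(D)$. This applies to $F(\ell)=\one\{\ell_0>0\}$. For $D=[-1,1]^3$ and every $\nu\in(0,1)$ we obtain
\begin{equation}\label{eq:cover}
P_y\big[\,|B(0,N)\cap\{X_t:t\ge0\}|>\nu|B(0,N)|\,\big]\sim\cC\,e^{-(N+\frac12)I}.
\end{equation}

\smallskip
The proof has a local and a global part. In the local part we use a tilted walk, as in~\cite{Li,CN}, but we stop it at the moment when $\cA_N$ is realized. This gives an exact formula for $P_y[\cA_N]$. We cut the tilted walk into about $N^{d-2}$ pieces and estimate the effect of adding one, two or three pieces. For $d=3$, the functional then turns out to be a quadratic polynomial in a Gaussian field, outside an event of super-polynomially small probability.

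The global part is an upper bound which loses only a power of $N$ when $d=3$, and which allows us to discard that event. It rests on a version of the isomorphism theorems of~\cite{BFS,Dy,LJ,SzIso}. Such theorems were used for upper bounds on self-intersection local times by Castell~\cite{Ca}. To avoid losing the leading order, we first deconvolve $F$ by the field that the isomorphism adds. The resulting Gaussian integral is estimated by partitioning and a transportation inequality, in the spirit of~\cite{Au}. Degenerate minimizers are handled by a reduction to a finite-dimensional Laplace integral; compare~\cite{Bo}.

\smallskip
The plan is as follows. Section~\ref{sec:prelim} contains notation and a calculus for local functions, and Section~\ref{sec:var} treats the variational problem. In Section~\ref{sec:tilt} we introduce the tilted walk, and in Section~\ref{sec:gauss} we prove the Gaussian approximation. The upper bound is derived in Section~\ref{sec:upper}. Section~\ref{sec:main} contains the main theorems and applications.

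Positive constants $c,C$ may change from line to line and may depend on $d,F,D,\nu,y$. The integer $N$ is always assumed to be large.

\section{Preliminaries}\label{sec:prelim}

In this section we fix notation and define derivatives of local functions. We write $\la x\ra=1+|x|$, $t_\pm=\max(\pm t,0)$, and
\[
n=N^{d-2},\qquad r_N=N^{d-4}+\log N.
\]
We fix an integer $R$ such that $U=B(0,RN)$ contains $D_N+B(0,N)$. Let $L(t)$ be the occupation field at time $t$, and set
\[
\Phi(\ell)=N^{-2}\sum_{z\in D_N}(F(\tau_z\ell)-\nu),\qquad T=\inf\{t:\Phi(L(t))>0\}.
\]
By~\eqref{eq:F} we have $\cA_N=\{T<\infty\}$, and on this event $X_T\in U$ and $\Phi(L(T))=O(N^{-2})$.

Let $\Delta_{\Z^d}$ be the generator of the walk, $g$ its Green function, and $\cE(h)=\frac1{4d}\sum_{x\sim x'}|h_x-h_{x'}|^2$ its Dirichlet form, the sum being over ordered pairs. By~\cite[Theorem~4.3.1]{LL}, $g(x,z)=\cG(x,z)+O(|x-z|^{-d})$. Thus $g(x,z)\asymp\la x-z\ra^{2-d}$, and the first and second differences of $g$ are $O(\la x-z\ra^{1-d})$ and $O(\la x-z\ra^{-d})$. In particular,
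\begin{equation}\label{eq:gsq}
N^{-2}\sum_{x\in U}g(x,z)^2\le Cr_N/n .
\end{equation}
Khas'minskii's lemma states that, for $f\ge0$,
\begin{equation}\label{eq:Kh}
\sup_xE_x\big[\exp\big(c\la f,L\ra/\|gf\|_\infty\big)\big]\le2 .
\end{equation}
By Jensen's inequality, it also holds with the numbers of visits in place of $L$.

For a measurable $G:[0,\infty)^B\to\R$, put
\[
\sD_\ell G=G(\cdot+\ell)-G,\qquad [G]=\sup_\ell\frac{\|\sD_\ell G\|_\infty}{1+|\ell|_1}.
\]
We use $\sD_\ell$ for functions of fields on $\Z^d$ as well. Let $g_B$ be the restriction of $g$ to $B\times B$, so that $e_B=g_B^{-1}1$ is the equilibrium measure of $B$. If $[G]<\infty$, we define
\[
\partial_xG=\sum_{a\in B}g_B^{-1}(x,a)E_a[\sD_{\tau_0L}G]\quad(x\in B),\qquad
G'=\sum_{x\in B}\partial_xG=\sum_{a\in B}e_B(a)E_a[\sD_{\tau_0L}G].
\]
These functions are bounded by $C[G]$. Since $[G]\le2\|G\|_\infty$, the operations can be iterated. The functions in~\eqref{eq:Sigma} are
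\begin{equation}\label{eq:thetax}
\vartheta_x(u)=\int_0^u\bbE[\partial_xF(\tau_0\cL^s)]\,\De s .
\end{equation}
The entrance distribution of $B$ is $H(x,a)=\sum_{b\in B}g(x,b)g_B^{-1}(b,a)$. Hence
\begin{equation}\label{eq:pot}
E_x[\sD_{\tau_0L}G]=\sum_{b\in B}g(x,b)\,\partial_bG,\qquad x\in\Z^d.
\end{equation}

Let $m_{x,x'}=\int_0^\infty P_x[\tau_0L(t)\in\cdot\,,X_t=x']\,\De t$. By reversibility, $m_{x,x'}=m_{x',x}$. The strong Markov property, applied in each index, gives
\begin{equation}\label{eq:m}
m_{x,x'}=\sum_{a,b\in B}H(x,a)H(x',b)\,m_{a,b}\qquad\text{on }\{\ell\ne0\}.
\end{equation}
By the last-exit decomposition, $\sum_bm_{a,b}e_B(b)$ is the law of $\tau_0L$ under $P_a$. Since $H(x,a)=g(x,0)(e_B(a)+O(\la x\ra^{-1}))$, it follows that, in supremum norm,
\begin{equation}\label{eq:bridge}
\int\sD_\ell G\;m_{x,x'}(\De\ell)=g(x,0)g(0,x')\Big(G'+O\big([G](\la x\ra^{-1}+\la x'\ra^{-1})\big)\Big).
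\end{equation}
Finally, for $h\in\mathbb C^B$ we define the real operator
\[
\sL_hG=\sum_{a,b\in B}\overline{(g_B^{-1}h)_a}\,(g_B^{-1}h)_b\int\sD_\ell G\;m_{a,b}(\De\ell).
\]
All these operators commute, and $\sL_1G=G'$. The Poisson description of random interlacements in $B$ reads $\bbE[G(\tau_0\cL^u)]=e^{u\sL_1}G(0)$.

\begin{lemma}\label{lem:theta}
The function $\vartheta$ extends to an entire function. For $j\ge1$, the derivative $\vartheta^{(j)}(u)=\bbE[F^{(j)}(\tau_0\cL^u)]$ is bounded on $[0,\infty)$, and $\vartheta'>0$ there. For $|h|\le M$,
\begin{equation}\label{eq:local}
e^{\sL_h}F(0)=\sum_{x\in B}\vartheta_x(|h_x|^2)+O_M\Big(\max_{x\in B}|h_x-h_0|^2\Big).
\end{equation}
\end{lemma}

\begin{proof}
The first claims follow from $\vartheta(u)=e^{u\sL_1}F(0)$. By~\eqref{eq:F}, $F'\ge0$ and $F'(0)>0$, so $\vartheta'>0$. Let $\delta=\max_x|h_x-h_0|$ and $u=|h_0|^2$. Expanding around the constant $h_0$ gives $\sL_h=u\sL_1+\sum_x(|h_x|^2-u)\partial_x+O(\delta^2)$. Both sides of~\eqref{eq:local} are therefore equal to $\vartheta(u)+\sum_x(|h_x|^2-u)\vartheta_x'(u)+O(\delta^2)$.
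\end{proof}

We borrow a notation from random matrix theory. We write $\xi\prec b$, or $\xi=O_\prec(b)$, if $\|\xi\|_{L^p}\le C(p,\delta)N^\delta b$ for all $p<\infty$ and $\delta>0$, uniformly in all other parameters. Such bounds are preserved by products, conditional expectations, maxima of polynomially many variables, and changes of measure with density at most $N^C$. An event is \emph{overwhelming} if its complement has probability $O(N^{-p})$ for every $p$.

\section{On the variational problem}\label{sec:var}

In this section we describe the minimizers, remove their possible degeneracy by a penalization, and compare the problem with its lattice version.

\begin{lemma}\label{lem:var}
\begin{itemize}
\item[i)] Every sequence $\phi_j\ge0$ with $\limsup\sE(\phi_j)\le I$ and $\liminf\Gamma(\phi_j)\ge0$ has a subsequence converging in $D^{1,2}$ to an element of $\cM$. Each $\varphi\in\cM$ satisfies $\Gamma(\varphi)=0$ and $\varphi=\cG(v\varphi)$, where $v=\lambda_\varphi\vartheta'(\varphi^2)\one_D$. Uniformly on $\cM$,
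\begin{equation}\label{eq:reg}
\|\varphi\|_{C^{1,1/2}(\R^d)}\le C,\quad\varphi\ge c\text{ on }[-R,R]^d,\quad c\le v\le C\text{ and }|\nabla v|\le C\text{ on }D.
\end{equation}
\item[ii)] If $\phi_j\in D^{1,2}$ and $\phi_j\to\varphi\in\cM$ in $L^2(D)$, then $\sE(\phi_j)\ge I+(\lambda_\varphi+o(1))\Gamma(\phi_j)$.
\item[iii)] There is $K\ge2+2\max_\cM\lambda_\varphi$ such that $\sE+K\Gamma_-\ge I+\Gamma_-$ on $D^{1,2}$.
\item[iv)] If $\vartheta$ is concave, then $\cM$ has one element.
\end{itemize}
\end{lemma}

\begin{proof}
The functional $\Gamma$ is $C^1$ on $L^2(D)$, and $D^{1,2}$ embeds compactly into $L^2(D)$. Hence a weak limit of $(\phi_j)$ is a minimizer, and convergence of the energies makes the convergence strong. Scaling shows that $\Gamma(\varphi)=0$. The equation is the Euler--Lagrange equation, whose multiplier is found by testing against $\varphi$. Since $v$ is bounded, \eqref{eq:reg} follows by the usual elliptic bootstrap and the compactness of $\cM$.

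For ii), the derivative of $t\mapsto\Gamma(\sqrt t\phi_j)$ tends to $I/\lambda_\varphi$ as $j\to\infty$ and $t\to1$. This function thus vanishes at some $t_j=1-(\lambda_\varphi/I+o(1))\Gamma(\phi_j)$, and $\sE(\phi_j)\ge I/t_j$.

If iii) failed, there would be $\phi_j\ge0$ with $\sE(\phi_j)<I-j\Gamma(\phi_j)_-$. Then $\Gamma(\phi_j)<0$ and $\Gamma(\phi_j)\to0$, which contradicts i) and ii).

For iv), we use the ground state identity
\begin{equation}\label{eq:q}
q(\phi):=\sE(\phi)-\int v\phi^2=\frac1{2d}\int\varphi^2|\nabla(\phi/\varphi)|^2\ge0.
\end{equation}
Concavity gives
\begin{equation}\label{eq:concave}
\sE(\phi)-\lambda_\varphi\Gamma(\phi)-I\ge q(\phi).
\end{equation}
So every minimizer is a multiple of $\varphi$.
\end{proof}

Let now $d=3$. Let $e_1,e_2,\dots$ be an orthonormal basis of $L^2(D)$ consisting of polynomials, extended by zero outside $D$. Given $m$, write $e=(e_1,\dots,e_m)$ and $\sP f=\int ef\in\R^m$. Set
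\[
K_0=1+\tfrac12\|\vartheta''\|_\infty\big(1+\max_\cM\lambda_\varphi\big),\qquad R_0=\big((2I+2)/K_0\big)^{1/2}.
\]
Let $\mathsf k(b)=K_0|b|^2$ for $|b|\le R_0$ and $\mathsf k(b)=K_0R_0(2|b|-R_0)$ otherwise. This function is convex and Lipschitz. For $\beta\in\R^m$ define
\[
\sJ_\beta(\phi)=\sE(\phi)+\mathsf k(\sP\phi^2-\beta),\qquad I(\beta)=\min\{\sJ_\beta(\phi):\Gamma(\phi)\ge0\}.
\]
Then $I(\beta)\ge I$, with equality exactly on the compact set $\cZ=\{\sP\varphi^2:\varphi\in\cM\}$.

\begin{prop}\label{prop:pin}
Let $d=3$. There are $m\ge1$ and a bounded open set $O\supseteq\cZ$ with the following properties. For $\beta\in O$ one has $I(\beta)\le I+1$, and the minimum $I(\beta)$ is attained at a unique $\varphi=\varphi_\beta\ge0$, which depends continuously on $\beta$. It satisfies $\Gamma(\varphi)=0$, $\varphi=\cG(v\varphi)$ and~\eqref{eq:reg}, where
\begin{equation}\label{eq:EL}
v=\lambda\vartheta'(\varphi^2)\one_D-\mu\cdot e,\qquad\mu=2K_0(\sP\varphi^2-\beta),\qquad|\mu|^2\le4K_0(I(\beta)-I),
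\end{equation}
and $c\le\lambda\le K/2$. If $\phi\ge0$ and $\sJ_\beta(\phi)\le2I+2$, then, with $q$ as in~\eqref{eq:q},
\begin{equation}\label{eq:coercive}
\sJ_\beta(\phi)-\lambda\Gamma(\phi)-I(\beta)\ge\tfrac12q(\phi)+\tfrac12\|\phi^2-\varphi^2\|_{L^2(D)}^2 .
\end{equation}
Moreover, $\beta\mapsto I(\beta)$ is real analytic on $O$.
\end{prop}

\begin{proof}
Fix $m$. As $\beta$ approaches $\cZ$, we have $I(\beta)\to I$, and non-negative minimizers approach $\cM$ by Lemma~\ref{lem:var}, i). They solve the Euler--Lagrange equation given by~\eqref{eq:EL} for some $\lambda\ge0$. Testing against $\varphi$ shows that $\lambda$ is close to the multiplier of a nearby element of $\cM$. So $\lambda>0$ and the constraint is active. If $O$ is small enough depending on $m$, then $\lambda\le1+\max_\cM\lambda_\varphi$, and~\eqref{eq:reg} holds with constants independent of $m$.

Let $h=\phi-\varphi$ and $\rho=\phi^2-\varphi^2$, and write $\|\cdot\|$ for the norm of $L^2(D)$. By~\eqref{eq:EL}, the left-hand side of~\eqref{eq:coercive} equals
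\begin{equation}\label{eq:identity}
q(\phi)+K_0|\sP\rho|^2-\lambda\int_D\big(\vartheta(\phi^2)-\vartheta(\varphi^2)-\vartheta'(\varphi^2)\rho\big).
\end{equation}
This is at least $q(\phi)+\|\rho\|^2-K_0(\|\rho\|^2-|\sP\rho|^2)$. We have $q(\phi)=q(h)$ and $|\rho|\ge\varphi|h|$, so $\sE(h)\le q(\phi)+C\|\rho\|^2$. By the H\"older and Sobolev inequalities, $\rho=h(\phi+\varphi)$ has norm at most $C\sE(h)^{1/2}$ in $W^{1,3/2}(D)$. This space embeds compactly into $L^2(D)$. Therefore $\|\rho\|^2-|\sP\rho|^2\le\delta_m\sE(h)$ with $\delta_m\to0$, and~\eqref{eq:coercive} follows for large $m$. It implies uniqueness, and continuity follows by compactness.

With $w=2\lambda\vartheta''(\varphi^2)\varphi^2\one_D$, define a symmetric operator $\sW$ by
\[
\la h,\sW h\ra=\int wh^2-4K_0|\sP(\varphi h)|^2.
\]
Take $\phi=|\varphi+th|$ in~\eqref{eq:coercive} and~\eqref{eq:identity}, with $h\in D^{1,2}$ bounded, and let $t\to0$. This gives
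\begin{equation}\label{eq:hess}
\la h,\sW h\ra\le\tfrac12q(h)-2\|\varphi h\|^2 .
\end{equation}
The map $(\varphi,\lambda,\beta)\mapsto(\varphi-\cG(v\varphi),\Gamma(\varphi))$, with $v$ defined by~\eqref{eq:EL}, is analytic on $C(D)\times\R\times\R^m$. Its derivative in $(\varphi,\lambda)$ is a compact perturbation of the identity. An element $(h,l)$ of its kernel satisfies
\[
h=\cG\big(vh+\sW h+l\vartheta'(\varphi^2)\varphi\one_D\big),\qquad\int_D\vartheta'(\varphi^2)\varphi h=0.
\]
Hence $q(h)=\la h,\sW h\ra$, and~\eqref{eq:hess} forces $h=0$ on $D$, and then $l=0$. The analytic implicit function theorem yields the last claim.
\end{proof}

If $\vartheta$ is concave, we take $m=0$ instead, so that $O$ is a point, $\mu=0$ and $\sW=w$. By~\eqref{eq:concave}, the inequalities~\eqref{eq:coercive} and~\eqref{eq:hess} then hold without their last terms, which is all that we use below. In both cases, for all $\phi\ge0$,
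\begin{equation}\label{eq:global}
\begin{aligned}
\sE(\phi)+j\int v\phi^2+(1+j)\,\mathsf k(\sP\phi^2-\beta)+K\Gamma(\phi)_-&\ge(1+j)I(\beta),&&\beta\in O,\ j\in\{0,1\},\\
\sJ_\beta(\phi)+K\Gamma(\phi)_-&\ge I+c,&&\beta\notin O.
\end{aligned}
\end{equation}
The first line is trivial if $\sJ_\beta(\phi)>2I+2$. Otherwise it follows from~\eqref{eq:coercive}, because its left-hand side is $(1+j)\sJ_\beta-jq+K\Gamma_-$. The second line follows from Lemma~\ref{lem:var}, i) and iii).

We call \emph{profile} an element of $\cM$, with $\lambda=\lambda_\varphi$ and $\mu=0$, or one of the functions $\varphi_\beta$. All estimates below are uniform over profiles.

For $h:\Z^d\to\mathbb C$, let $\wh h$ be the multilinear interpolation of $z/N\mapsto|h_z|$, and put
\[
\Theta(h)=N^{-2}\sum_{z\in D_N}\big(e^{\sL_{\tau_zh}}F(0)-\nu\big).
\]

\begin{lemma}\label{lem:discrete}
Let $h=h_N$ vanish at infinity, with $|h|\le M$ and $\cE(h)\le Mn$. Then
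\[
n\sE(\wh h)\le\cE(h),\qquad\Theta(h)=n\Gamma(\wh h)+O_M(N^{d-3}).
\]
If $\wh h_N\to\varphi\in\cM$ in $L^2_{\rm loc}$, the last error is $\Sigma_N(\varphi)+o(N^{d-3})$. For profiles $\varphi$ and $\wt\varphi$,
\begin{equation}\label{eq:equi}
|\Sigma_N(\varphi)|\le CN^{d-3},\qquad|\Sigma_N(\varphi)-\Sigma_N(\wt\varphi)|\le CN^{d-3}\big(\|\varphi-\wt\varphi\|_\infty+N^{-1/2}\big).
\end{equation}
\end{lemma}

\begin{proof}
Each partial derivative of $\wh h$ is a convex combination of difference quotients of $|h|$, so the first bound is Jensen's inequality. On each cell, $\vartheta(\wh h^2)$ differs from the interpolation of $\vartheta(|h|^2)$ by at most a constant times the squared oscillation of $h$. Together with~\eqref{eq:local}, this gives
\begin{equation}\label{eq:layer}
\Theta(h)-n\Gamma(\wh h)=N^{-2}\sum_zb_z(|h_z|^2)+O(N^{d-4}).
\end{equation}
Here $b_z(u)=\sum_x\one_{D_N+x}(z)\vartheta_x(u)-\nu\one_{D_N}(z)-a_z(\vartheta(u)-\nu)$, and $a_z$ is the integral over $ND$ of the multilinear hat function at $z$. The functions $b_z$ are uniformly Lipschitz. They vanish unless $z$ lies in the layer of points within distance $C$ of $N\partial D$, which has $O(N^{d-1})$ elements. This proves the second bound.

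For $h=\varphi(\cdot/N)$ we have $\Theta(h)=\Sigma_N(\varphi)+O(N^{d-4})$ and $\wh h=\varphi+O(N^{-3/2})$. The right-hand side of~\eqref{eq:layer} is then $\Sigma_N(\varphi)+O(N^{d-7/2})$, which proves~\eqref{eq:equi}.

Let $\Omega=(-R,R)^d$. By the trace inequality, the integral of $f^2$ over the $C/N$-neighborhood of $\partial D$ is at most $CN^{-1}\|f\|_{L^2(\Omega)}\|f\|_{H^1(\Omega)}$. We apply this to $f=\wh h_N-\varphi$. If $\wh h_N\to\varphi$, the sum of $(|h_z|-\varphi(z/N))^2$ over the layer is $o(N^{d-1})+O(n)$. The remaining claim now follows from~\eqref{eq:layer} and the Cauchy--Schwarz inequality.
\end{proof}

\section{The tilted walk and its pieces}\label{sec:tilt}

In this section we attach a tilted walk to a profile $\varphi$, cut it into pieces, and estimate means and fluctuations of functions of these pieces. Define
\[
\varphi_N=N^{-2}g\big((v\varphi)(\cdot/N)\big),\quad v_N=-\frac{\Delta_{\Z^d}\varphi_N}{\varphi_N},\quad\bu=\varphi_N^2,\quad\bar n=\cE(\varphi_N)=\la v_N,\bu\ra,\quad\pi=\frac{v_N\bu}{\bar n}.
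\]
Comparing the sum with the integral cell by cell, we find $\varphi_N=\varphi(\cdot/N)+O(1/N)$. Hence $\varphi_N$ has increments $O(1/N)$, the function $v_N$ vanishes outside $D_N$, $N^2v_N=v(\cdot/N)+O(1/N)$, and $\bar n\asymp n$.

\begin{lemma}\label{lem:energy}
One has $\Theta(\varphi_N)=O(N^{d-3})$ and
\[
\bar n-\lambda\Theta(\varphi_N)=n\sE(\varphi)-\lambda\Sigma_N(\varphi)+O\big((|\mu|+N^{-1/2})N^{d-3}\big).
\]
\end{lemma}

\begin{proof}
Let $a=2N^{-2}\sum_z(v\varphi)(z/N)(\varphi_N(z)-\varphi(z/N))$, so that $a=O(N^{d-3})$. Let $\varphi^*(z)$ be the average of $\varphi$ over the cube of side $1/N$ centered at $z/N$. It equals $\varphi(z/N)+O(N^{-3/2})$. By convexity and Jensen's inequality,
\begin{align*}
\bar n&\le\cE(\varphi^*)+2\la-\Delta_{\Z^d}\varphi_N,\varphi_N-\varphi^*\ra\le n\sE(\varphi)+a+O(N^{d-7/2}),\\
\bar n&\ge n\sE(\wh{\varphi_N})\ge n\sE(\varphi)+2n\int v\varphi\,(\wh{\varphi_N}-\varphi)=n\sE(\varphi)+a+O(N^{d-7/2}).
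\end{align*}
Next, expand~\eqref{eq:local} to first order in $\varphi_N-\varphi(\cdot/N)$. In the linear term, replacing $D_N+x$ by $D_N$ costs $O(N^{d-4})$. By~\eqref{eq:EL} we obtain $\lambda\Theta(\varphi_N)=\lambda\Sigma_N(\varphi)+a+O(|\mu|N^{d-3}+N^{d-4})$.
\end{proof}

Let $\wt P_x$ be the law of the walk that jumps from $x'$ to a neighbor $x''$ at rate $\varphi_N(x'')/(2d\varphi_N(x'))$. We call $A_t=\la v_N,L(t)\ra$ its \emph{clock}. The density of $\wt P_x$ with respect to $P_x$ up to time $t$ is $e^{A_t}\varphi_N(X_t)/\varphi_N(x)$. So, if $\xi\ge0$ depends on the path up to time $T$, then
\begin{equation}\label{eq:Girsanov}
E_y[\xi;T<\infty]=\wt E_y\Big[\frac{\varphi_N(y)}{\varphi_N(X_T)}e^{-A_T}\xi;\,T<\infty\Big].
\end{equation}

We cut the tilted walk at the points of a Poisson process of rate $v_N(X_t)$. Denote by $\ell^i$ the occupation field of the $i$-th piece, and by $x_{i-1},x_i$ its endpoints. The law $Q_x$ of a piece started at $x$ is given by
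\begin{equation}\label{eq:piece}
Q_x[\,\xi;\text{ the piece ends at }x']=\frac{(v_N\varphi_N)(x')}{\varphi_N(x)}\int_0^\infty E_x[\xi(X_{[0,t]});X_t=x']\,\De t.
\end{equation}
It has total mass one. The chain $(x_i)$ has kernel $\Pi(x,x')=g(x,x')(v_N\varphi_N)(x')/\varphi_N(x)$. This kernel is reversible for $\pi$ and satisfies Doeblin's condition
\begin{equation}\label{eq:Doeblin}
\Pi(x,x')\ge c\,\pi(x'),\qquad x,x'\in D_N.
\end{equation}
We write $L^S=\sum_{i\in S}\ell^i$ and $L^k=L^{\{1,\dots,k\}}$. All sets $S$ below are deterministic subsets of $\{1,\dots,\lfloor2\bar n\rfloor\}$. Since $\pi(y)\ge cN^{-d}$, a bound $\prec$ under $\wt P_\pi$ also holds under $\wt P_y$.

\subsection{A single piece}
Given an integer $\sigma\le N$, let $\sB$ be the operator that averages over the cubes of a tiling of $\Z^d$ with side $\sigma$.

\begin{lemma}\label{lem:one}
Let $x\in D_N$, and let $\ell(t)$ be the occupation field up to time $t$ of a piece with law $Q_x$ and total field $\ell$. Let $f$ be deterministic and supported in $U$.
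\begin{itemize}
\item[i)] If $f\ge0$, then $\sum_zf_z(\ell_z+\one\{\tau_z\ell\ne0\})\prec\|gf\|_\infty$.
\item[ii)] If $[G_z]\le f_z$ for all $z$, then
\[
\sup_t\Big|\sum_z\big(G_z(\tau_z\ell(t))-G_z(0)-G_z'(0)\ell_z(t)\big)\Big|\prec\big(\|f\|_\infty\|gf\|_\infty\big)^{1/2}.
\]
\item[iii)] If $d=3$, then $\sup_t|\la\ell(t),f-\sB f\ra|\prec(\sigma N)^{1/2}\sup_{x'}\sum_z|f_z|\la x'-z\ra^{-2}$.
\end{itemize}
\end{lemma}

\begin{proof}
By~\eqref{eq:piece}, $Q_x[\xi]\le CN^{-2}E_x[\la\one_U,L\ra\sup_t\xi(X_{[0,t]})]$ for $\xi\ge0$. By the Cauchy--Schwarz inequality, it suffices to prove the claims for the simple random walk. Then i) follows from~\eqref{eq:Kh}.

For ii), assume $\|f\|_\infty=1$ and put $a=\|gf\|_\infty$. The function $\ell\mapsto\ell_0$ has derivative $1$. After subtracting an affine function, we may thus assume that $G_z(0)=G_z'(0)=0$ and $[G_z]\le Cf_z$. Then $|G_z'(\tau_zL(t))|\le Cf_z^*$, where $f^*_z=f_z\one\{\tau_zL\ne0\}$. By~\eqref{eq:pot}, the martingale with terminal value $\sum_zG_z(\tau_zL)$ is
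\[
M_t=\sum_zG_z(\tau_zL(t))+\sum_z\sum_{b\in B}g(X_t,z+b)\,\partial_bG_z(\tau_zL(t)).
\]
When $X_t=x'$, the second sum is bounded by $C\sum_zf_z\la x'-z\ra^{1-d}+C(gf^*)(x')$. The first of these terms is at most $C(a\log N)^{1/2}$, by the Cauchy--Schwarz inequality. The second attains its maximum in $U$. By i) and $g^2\le C\la\cdot\ra^{1-d}$, this maximum is also $\prec a^{1/2}$.

The martingale is absolutely continuous between jumps of $X$, because it is an average over an exponential holding time at $X_t$. At a jump from $x'$, it changes by at most
\[
j(x')=C\sum_z\big(f_z\la x'-z\ra^{-d}+f^*_z\la x'-z\ra^{1-d}\big).
\]
Let $\varrho(x')=1\wedge(N/|x'|)^2$. Then $\sup j/\varrho\prec1$: use i) and a union bound on $B(0,2RN)$, and use $\|f^*\|_1\prec N^2$ outside. Let $\sn$ denote the numbers of visits. We have $\varrho(x')\le C\varrho(x'-z)$ for $z\in U$, and $\|\varrho\la\cdot\ra^{-d}\|_1\le C\log N$. So~\eqref{eq:Kh} gives
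\[
\sum_{x',z}\sn_{x'}\varrho(x')f_z\la x'-z\ra^{-d}\prec a,\qquad
\max_{z\in U}\sum_{x'}\sn_{x'}\varrho(x')\la x'-z\ra^{1-d}\prec1,\qquad\|f^*\|_1\prec a.
\]
Hence the quadratic variation of $M$ is at most $\la\sn,j^2\ra\prec a$, and ii) follows from the Burkholder--Davis--Gundy inequality.

For iii), let $b$ be the supremum on the right and $h=g(f-\sB f)$. We have $\sB g(x',\cdot)\le Cg(x',\cdot)$ and $|(1-\sB)g(x',\cdot)|\le C\sigma\la x'-\cdot\ra^{-2}$. Thus $\|h\|_\infty\le C\sigma b$ and $\|g|f-\sB f|\|_\infty\le CNb$. The martingale $\la L(t),f-\sB f\ra+h(X_t)$ has quadratic variation at most $C\la\sn,h^*\ra$, where $h^*=\Delta_{\Z^d}(h^2)-2h\Delta_{\Z^d}h\ge0$. Since $gh^*=-h^2+2g(h(f-\sB f))\le C\sigma Nb^2$, we conclude as before.
\end{proof}

From now on, occupation fields of pieces are restricted to $U$. By i),
\begin{equation}\label{eq:sparse}
\|\ell\|_1\prec N^2,\qquad\sup_{x'}\sum_z\ell_z\la x'-z\ra^{-2}\prec1,\qquad
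\|g\ell\|_\infty\prec\begin{cases}N,&d=3,\\1,&d\ge4.\end{cases}
\end{equation}

\subsection{Fluctuations and means}
A \emph{fresh piece} is a piece with law $Q_\pi$ that is independent of everything else.

\begin{lemma}\label{lem:conc}
Let $f$ be a function of a field. It may also depend on a random variable $\zeta$ independent of the walk. Let $b\ge N^{-C}$ and let $\ell$ be a fresh piece. Assume that $f(L^{S'})\prec N^C$ and $\sD_\ell f(L^{S'})\prec b$ whenever $S'\subseteq S$ and $|S\setminus S'|\le2\log^2N$. Then, under $\wt P_\pi$,
\[
\sD_{\ell^i}f(L^{S'})\prec b\quad(i\notin S'),\qquad f(L^S)-\wt E_\pi[f(L^S)\,|\,\zeta]\prec|S|^{1/2}\,b .
\]
\end{lemma}

\begin{proof}
Given the other pieces and its own endpoints, the $i$-th piece has the law $Q_\pi$ conditioned on these endpoints. The conditioning event has probability at least $cN^{-2d}$. Replacing $\ell$ by $\ell^i$ is therefore a change of measure with polynomial density, which proves the first bound.

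Reveal the pieces one at a time, given $\zeta$, and consider the martingale increments of $f(L^S)$. Let $S_i=S\setminus[i,i+\log^2N]$. By the first bound, $f(L^S)-f(L^{S_i})\prec b$, and this difference vanishes for all but $2|S|\log^2N$ values of $i$. By~\eqref{eq:Doeblin}, the pieces after time $i+\log^2N$ have, given the first $i$ pieces, a density $1+O(e^{-c\log^2N})$ with respect to their stationary law. So the $i$-th increment of $f(L^{S_i})$ is super-polynomially small in every $L^p$. Burkholder's inequality gives the claim.
\end{proof}

By~\eqref{eq:piece}, $Q_\pi[\ell]=\bu/\bar n$. For bounded $f$ supported in $U$, the lemma thus gives
\begin{equation}\label{eq:linear}
N^{-2}\big\la f,L^S-|S|\bu/\bar n\big\ra\prec|S|^{1/2}.
\end{equation}
We have $\Pi g(\cdot,z)\le Cg(\cdot,z)$ and $\Pi^dg(\cdot,z)\le C/n$ on $U$. With~\eqref{eq:Doeblin}, this shows that
\begin{equation}\label{eq:decay}
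|f|\le g(\cdot,z),\quad\pi(f)=0\qquad\Longrightarrow\qquad|\Pi^rf|\le Ce^{-cr}g(\cdot,z)\text{ on }U.
\end{equation}

For $d=3$ we also need covariances. Define kernels on $U\times U$ by
\[
\wh g=\sum_{r\ge0}\Big((gv_N)^rg-\frac{\varphi_N\otimes\varphi_N}{\bar n}\Big),\qquad
s_N=2\varphi_N(\wh g-g)\varphi_N+\frac{\bu\otimes\bu}{\bar n}.
\]
Note that $\wh g(v_N\varphi_N)=0$. By~\eqref{eq:Doeblin}, the terms with $r\ge1$ are $O(e^{-cr}/N)$. The functions $\cG(x,\cdot)$ are locally square integrable. If the profile converges to some $\varphi\in\cM$, it follows that
\begin{equation}\label{eq:gamma}
N(\wh g-g)(\lfloor Nx\rfloor,\lfloor Nx'\rfloor)\to\gamma(x,x')\quad\text{uniformly on }[-R,R]^6,
\end{equation}
and that $\gamma$ is continuous. By~\eqref{eq:piece}, $\bar n\,\wt E_\pi[\ell^1\otimes\ell^{1+r}]$ equals $\varphi_N(gv_N)^rg\varphi_N$ for $r\ge1$, and $2\varphi_Ng\varphi_N$ for $r=0$. Therefore
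\begin{equation}\label{eq:cov}
\mathrm{Cov}(L^k)=\frac k{\bar n}\big(2\varphi_Ng\varphi_N+s_N\big)+O(N^{-2}).
\end{equation}

\begin{lemma}\label{lem:mean}
Let $z\in D_N$ and $\sL=\sL_{\tau_z\varphi_N}$. If $[G]\le C$ and $s=|S|/\bar n$, then
\begin{equation}\label{eq:mean}
\wt E_\pi[G(\tau_zL^S)]=e^{s\sL}G(0)+O(r_N/n)=\bbE[G(\tau_0\cL^{s\bu_z})]+O(N^{-1}\log N).
\end{equation}
If $d=3$ and $k=\lfloor\bar n\rfloor$, then, uniformly in $z$,
\begin{equation}\label{eq:finemean}
\wt E_\pi[F(\tau_zL^k)]=e^{\sL}F(0)+\Big(\frac k{\bar n}-1\Big)\bu_z\vartheta'(\bu_z)+\frac12\vartheta''(\bu_z)s_N(z,z)+o(N^{-1}).
\end{equation}
\end{lemma}

\begin{proof}
We omit $\tau_z$ from the notation. By~\eqref{eq:piece} and~\eqref{eq:m}, adding a fresh piece acts on local functions as $\mathsf M=1+\sL/\bar n$. We replace the pieces by fresh ones, starting from the last. For $j\in S$, put
\[
G_j=\mathsf M^{|S\cap(j,\infty)|}G,\qquad L^{<j}=L^{S\cap[1,j)},\qquad f_j(x,\ell)=(Q_x-Q_\pi)[G_j(\ell+\cdot)].
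\]
Then $\wt E_\pi[G(L^S)]-\mathsf M^{|S|}G(0)=\sum_{j\in S}\wt E_\pi[f_j(x_{j-1},L^{<j})]$. We have $|f_j(x,\ell)|\le Cg(x,z)$ and $\pi(f_j(\cdot,\ell))=0$. Telescoping once more, this sum becomes $\sum_{i<j}t_{ij}$, over $i,j\in S$, where
\[
t_{ij}=\wt E_\pi\big[\Pi^{j-i-1}f_j(x_i,L^{<i}+\ell^i)-\Pi^{j-i-1}f_j(x_i,L^{<i})\big].
\]
The $i$-th piece visits $z+B$ and ends at $x$ with probability at most $Cn^{-1}N^{-2}g(z,x)$. By~\eqref{eq:decay},
\begin{equation}\label{eq:tij}
|t_{ij}|\le Ce^{-c(j-i)}n^{-1}N^{-2}\sum_{x\in D_N}g(x,z)^2.
\end{equation}
Now~\eqref{eq:mean} follows from~\eqref{eq:gsq}, $\mathsf M^{|S|}=e^{s\sL}+O(1/n)$ and $\sL=\bu_z\sL_1+O(1/N)$.

For~\eqref{eq:finemean}, take $G=F$ and $S=\{1,\dots,k\}$, and fix $j-i$. With a fresh piece $\ell$,
\[
t_{ij}=\wt E_\pi[\sD_{\ell^i}(\sD_{\ell^j}-\sD_\ell)G_j(L^{<i})].
\]
Given all endpoints, the pieces are independent. We apply~\eqref{eq:bridge} to each of the two differences. Since $\int\ell_0\,m_{x,x'}(\De\ell)=g(x,0)g(0,x')$, we obtain
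\[
t_{ij}=\wt E_\pi\big[\ell^i_z(\ell^j_z-\bu_z/\bar n)\,G_j''(L^{<i})\big]+O(N^{-3}\log N).
\]
The error comes from summing the remainders in~\eqref{eq:bridge} over the endpoints. The largest contribution, for $j=i+1$, is $CN^{-3}\sum_{x\in U}\la x-z\ra^{-3}$.

Given the first $i-1$ pieces, the mean of $\ell^i_z(\ell^j_z-\bu_z/\bar n)$ is a function of $x_{i-1}$ bounded by $Cg(x_{i-1},z)/N$. Its norm in $L^2(\pi)$ is $O(N^{-2})$. Deleting the last $\lceil\log^2N\rceil$ pieces changes $L^{<i}$ on $z+B$ with probability $o(1)$. By~\eqref{eq:Doeblin}, the expectation therefore factorizes up to $o(N^{-2})$. By~\eqref{eq:mean},
\[
t_{ij}=\vartheta''(\bu_z)\,\mathrm{Cov}(\ell^i_z,\ell^j_z)+o(N^{-2}),
\]
uniformly in $i$ and $z$. Using~\eqref{eq:tij} for domination, we get
\[
\sum_{i<j}t_{ij}=\tfrac12\vartheta''(\bu_z)\big(s_N(z,z)+\bu_z^2/\bar n\big)+o(N^{-1}).
\]
It remains to use $\mathsf M^k=e^{\sL}\big(1+(k/\bar n-1)\sL-\sL^2/(2\bar n)\big)+O(N^{-2})$.
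\end{proof}

\section{Gaussian approximation in dimension three}\label{sec:gauss}

In this section $d=3$, and we evaluate the right-hand side of~\eqref{eq:Girsanov} on an overwhelming event. We consider profiles $\varphi_\beta$, where $\beta=\beta_N$ satisfies
\begin{equation}\label{eq:ON}
\beta_N\in O_N:=\{\beta\in O:I(\beta)\le I+N^{-1}\log^2N\},\qquad\beta_N\to\beta_*\in\cZ.
\end{equation}
By~\eqref{eq:EL}, $|\mu|\le CN^{-1/2}\log N$. Set
\[
\varepsilon=\tfrac1{100},\quad\sigma=\lfloor N^{1-\varepsilon}\rfloor,\quad W=N^{1/2+\varepsilon/8},\quad k_\pm=\lfloor\bar n\pm W\rfloor,\quad\omega=\vartheta''(\bu)\one_{D_N},
\]
\[
\cQ(\rho)=\tfrac12N^{-2}\la\sB\rho,\omega\sB\rho\ra,\qquad c_N=N^{-2}\sum_z\omega_z(\sB\varphi_Ng\varphi_N\sB)(z,z)=O(N^\varepsilon).
\]
The \emph{window} is the time interval between the ends of the pieces $k_-$ and $k_+$.

\begin{prop}\label{prop:expand}
On an event that is overwhelming under $\wt P_y$, for all $t$ in the window,
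\[
\Phi(L(t))=\Theta(\varphi_N)+N^{-2}\la\vartheta'(\bu)\one_{D_N},L(t)-\bu\ra+\cQ(L(t)-\bu)-c_N+o(1),
\]
with a deterministic bound on the term $o(1)$.
\end{prop}

\begin{proof}
We may work under $\wt P_\pi$. For a field $\Lambda$, let
\[
f(\Lambda)=\Phi(\Lambda)-N^{-2}\la\vartheta'(\bu)\one_{D_N},\Lambda-\bu\ra-\cQ(\Lambda-\bu).
\]
Let $\ell$ be the field of an initial segment of a fresh piece, and let $\ell',\ell''$ be further fresh pieces. Define
\begin{align*}
f_1(\Lambda)&=N^{-2}\sum_{z\in D_N}\ell_z\big(F'(\tau_z\Lambda)-\vartheta'(\bu_z)\big)-N^{-2}\la\sB\ell,\omega\sB(\Lambda-\bu)\ra,\\
f_2(\Lambda)&=N^{-2}\sum_{z\in D_N}\ell_z\ell'_z\big(F''(\tau_z\Lambda)-\omega_z\big).
\end{align*}
We estimate $f_2$, $f_1$ and $f$, in this order, at $\Lambda=L^S$ with $s=|S|/\bar n=1+O(W/N)$.

\emph{Step 1.} By~\eqref{eq:sparse} and Lemma~\ref{lem:one}, i), we have $\la\ell,\ell'\ra\prec N$ and $\|g(\ell\ell')\|_\infty\prec1$. The first bound and~\eqref{eq:mean} show that the conditional mean of $f_2$ given $\ell,\ell'$ is $\prec WN^{-2}$. The second bound and the boundedness of $F''$ give $\sD_{\ell''}f_2\prec N^{-2}$. By Lemma~\ref{lem:conc}, $f_2\prec WN^{-2}$.

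\emph{Step 2.} By Lemma~\ref{lem:one}, iii), and~\eqref{eq:sparse},
\begin{equation}\label{eq:smooth}
\la\ell,\omega\ell'\ra-\la\sB\ell,\omega\sB\ell'\ra=\la\ell,(1-\sB)\omega\ell'\ra+\la\ell',(1-\sB)\omega\sB\ell\ra\prec N^{1-\varepsilon/2}.
\end{equation}
Apply Lemma~\ref{lem:one}, ii), to the piece $\ell'$ and $G_z=\ell_zF'(\tau_z\Lambda+\cdot)$. Its error term is $\prec N^{1/2}$, so
\[
\sD_{\ell'}f_1=f_2+O_\prec(N^{-1-\varepsilon/2})\prec N^{-1-\varepsilon/2}.
\]
By~\eqref{eq:mean}, the conditional mean of $f_1$ given $\ell$ is
\[
(s-1)N^{-2}\big(\la\ell,\omega\bu\ra-\la\sB\ell,\omega\sB\bu\ra\big)+O_\prec(N^{-1+\varepsilon/4}).
\]
Averaging~\eqref{eq:smooth} over $\ell'$ shows that the bracket is $\prec N^{2-\varepsilon/2}$. By Lemma~\ref{lem:conc}, we get $f_1\prec N^{-1/2-3\varepsilon/8}$.

\emph{Step 3.} Apply Lemma~\ref{lem:one}, ii), with $G_z=F(\tau_z\Lambda+\cdot)$. By~\eqref{eq:sparse}, $|\cQ(\ell)|\le CN^{-2}\|\ell\|_1\|\sB\ell\|_\infty\prec\sigma^{-1}$. Hence
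\begin{equation}\label{eq:addone}
\sD_\ell f=f_1+O_\prec(N^{-1+\varepsilon})\prec N^{-1/2-3\varepsilon/8}.
\end{equation}
This also holds for the supremum over all initial segments. Indeed, the error term is uniform, and $f_1$ is linear in $\ell$ with coefficients $\prec1$. So it suffices to take a union bound over the segments with $\|\ell\|_1\in N^{-1}\Z$.

Let $k=\lfloor\bar n\rfloor$. By Lemma~\ref{lem:conc}, $f(L^k)-\wt E_\pi[f(L^k)]\prec N^{-3\varepsilon/8}$. The change of measure in the proof of that lemma transfers~\eqref{eq:addone} to the pieces in the window. Summing over these, we get $\sup_t|f(L(t))-f(L^k)|\prec N^{-\varepsilon/4}$. Finally, by~\eqref{eq:finemean} and~\eqref{eq:cov},
\[
\wt E_\pi[f(L^k)]=\Theta(\varphi_N)-c_N+\tfrac12N^{-2}\sum_z\omega_z(s_N-\sB s_N\sB)(z,z)+o(1).
\]
The term containing the sum tends to zero by~\eqref{eq:gamma}.
\end{proof}

For a field $\rho$, put $p(\rho)=N^{-3}\sum_ze(z/N)\rho_z\in\R^m$. Let $\bx(\rho)$ be the vector with coordinates $N^{-5/2}\la f,\rho\ra$, where $f$ ranges over the functions $e_j(\cdot/N)$, $j\le m$, and the indicators of the cubes of the tiling that meet $D_N$. Its dimension is $k_0\le CN^{3\varepsilon}$. Both $\cQ(\rho)$ and $N|p(\rho)|^2$ are quadratic forms in $\bx(\rho)$, and the absolute values of their coefficients have sum $O(N^{6\varepsilon})$. Define
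\[
Y=L^{k_-}-\la v_N,L^{k_-}\ra\,\bu/\bar n.
\]

We use the coupling of Zaitsev~\cite{Za}, in the form~\cite[(1.1)]{BM}. A sum of independent centered vectors in $\R^{k_0}$, each of norm at most $b$, can be coupled with a centered Gaussian vector of the same covariance so that their distance exceeds $\delta$ with probability at most $Ck_0^2\exp(-c\delta/(k_0^2b))$. The constants are universal.

\begin{lemma}\label{lem:coupling}
Under $\wt P_y$, the field $Y$ can be coupled with a centered Gaussian field $\mathsf Y$ on $U$ with covariance $2\varphi_N\wh g\varphi_N$, so that $|\bx(Y)-\bx(\mathsf Y)|\le2N^{-1/10}$ on an overwhelming event.
\end{lemma}

\begin{proof}
The field $Y$ is a sum over pieces, whose terms are centered under $\wt P_\pi$. Group the pieces into blocks of length $\lfloor N^{1/2}\rfloor$, each preceded by a gap of length $\lceil\log^2N\rceil$. By~\eqref{eq:linear}, the gaps and the last incomplete block together contribute $\prec N^{-1/4}$ to each coordinate of $\bx(Y)$, and so does each block. By~\eqref{eq:Doeblin}, the blocks agree with independent stationary ones on an overwhelming event. We truncate their contributions at norm $N^{-1/5}$ and recenter them, which changes means and covariances by super-polynomially small amounts. Zaitsev's coupling with $\delta=N^{-1/10}$ then succeeds on an overwhelming event, since $6\varepsilon<1/10$.

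The map $\rho\mapsto\rho-\la v_N,\rho\ra\bu/\bar n$ sends the covariance $2\varphi_Ng\varphi_N+s_N$ to $2\varphi_N\wh g\varphi_N$. By~\eqref{eq:cov}, the covariance of our Gaussian vector thus differs from that of $\bx(\mathsf Y)$ by $O(N^{-1/3})$ in each entry. The square roots of these matrices differ by $O(k_0^{1/2}N^{-1/6})$ in operator norm. So the two Gaussian vectors can be coupled within distance $\prec k_0N^{-1/6}$.
\end{proof}

Set $\pen(\rho)=N\mathsf k(p(\rho)-\beta)$. For $\varphi\in\cM$, with the notation~\eqref{eq:vw}, define
\begin{equation}\label{eq:Cphi}
\cC(\varphi)=\frac{\varphi(0)\int v\varphi}I\exp\Big(\frac12\int w(x)\gamma(x,x)\,\De x-2K_0\sum_{j\le m}\la\varphi e_j,\wh\cG\varphi e_j\ra\Big){\det}_2(1-\wh\cG\sW)^{-1/2}.
\end{equation}
For $m=0$ this is~\eqref{eq:C}. The next proof shows that the determinant is positive, so $\cC(\cdot)$ is a positive continuous function on $\cM$.

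\begin{prop}\label{prop:local}
Under~\eqref{eq:ON}, there are overwhelming events $\mathcal O_N\subseteq\{T<\infty\}$, on an extension of the probability space, such that with $\varphi_*=\varphi_{\beta_*}$,
\[
\wt E_y\Big[\frac{\varphi_N(y)}{\varphi_N(X_T)}e^{-A_T-\pen(L(T))};\mathcal O_N\Big]\sim\cC(\varphi_*)\exp\big(-NI(\beta_N)+\lambda_{\varphi_*}\Sigma_N(\varphi_*)\big).
\]
\end{prop}

\begin{proof}
\emph{Step 1: the exponent.} All statements in this step hold on an overwhelming event $\mathcal O_N$. By~\eqref{eq:EL},
\[
\lambda\vartheta'(\bu)\one_{D_N}=N^2v_N+\mu\cdot e(\cdot/N)+O(1/N).
\]
For $t$ in the window, write
\[
L(t)-\bu=Y+(A_t-\bar n)\bu/\bar n+Y'(t).
\]
Then $\la v_N,Y\ra=\la v_N,Y'(t)\ra=0$. For bounded $f$, \eqref{eq:linear} gives $N^{-2}\la f,Y\ra\prec N^{1/2}$ and $\sup_tN^{-2}|\la f,Y'(t)\ra|\prec W^{1/2}$. It also shows that $A_t=\bar n\pm W+O_\prec(N^{1/2})$ at the two ends of the window. In particular, $|\cQ(L(t)-\bu)|\le N^{7\varepsilon}$. Proposition~\ref{prop:expand} now reads
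\[
\lambda\Phi(L(t))=\big(1+O(N^{-1/3})\big)(A_t-\bar n)+\lambda\Theta(\varphi_N)+N\mu\cdot p(Y)+\lambda\big(\cQ(L(t)-\bu)-c_N\big)+o(1).
\]
Here $\Theta(\varphi_N)=O(1)$ and $N\mu\cdot p(Y)\prec1$. So $\Phi(L(t))$ changes sign in the window, $T$ lies in the window, and $|A_T-\bar n|\le CN^{7\varepsilon}$. Consequently $\|\bx(L(T)-\bu)-\bx(Y)\|_\infty\le N^{-1/5}$. By Lemma~\ref{lem:coupling},
\begin{equation}\label{eq:AT}
A_T=\mathfrak t+o(1),\qquad\mathfrak t:=\bar n-\lambda\Theta(\varphi_N)-N\mu\cdot p(Y)-\lambda(\cQ(\mathsf Y)-c_N).
\end{equation}
We have $2K_0(p(\bu)-\beta)=\mu+O(1/N)$, and $\mathsf k$ is quadratic near zero. Thus
\[
\pen(L(T))=N\mathsf k(\sP\varphi_\beta^2-\beta)+N\mu\cdot p(Y)+NK_0|p(\mathsf Y)|^2+o(1).
\]
The terms $N\mu\cdot p(Y)$ cancel. By Lemma~\ref{lem:energy} and~\eqref{eq:equi},
\begin{equation}\label{eq:exponent}
-A_T-\pen(L(T))=-NI(\beta_N)+\lambda_{\varphi_*}\Sigma_N(\varphi_*)+\mathsf R+o(1),
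\end{equation}
where $\mathsf R=\lambda(\cQ(\mathsf Y)-c_N)-NK_0|p(\mathsf Y)|^2$.

\emph{Step 2: the Gaussian integral.} Continuum objects now refer to $\varphi=\varphi_*$. Write $\mathsf Y_z=2N^{-1/2}\varphi_N(z)h(z/N)$, with $h$ constant on cells. By~\eqref{eq:gamma}, $h$ has covariance $\frac12\wh\cG_N$ on $L^2([-R,R]^3)$, where $\wh\cG_N\to\wh\cG$ in Hilbert--Schmidt norm. Also $\mathsf R=\la h,\sW_Nh\ra-\lambda c_N$, where the symmetric operators $\sW_N$ converge strongly to $\sW$. Hence, in Hilbert--Schmidt norm,
\[
\mathsf T_N=\wh\cG_N^{1/2}\sW_N\wh\cG_N^{1/2}\longrightarrow\mathsf T=\wh\cG^{1/2}\sW\wh\cG^{1/2}.
\]
For $f\in L^2([-R,R]^3)$, the function $h'=\wh\cG f$ is bounded. It satisfies $h'=\cG(f+vh')-\la\varphi,f\ra\varphi/I$ and $\int v\varphi h'=0$, so $q(h')=\la f,\wh\cG f\ra$. By~\eqref{eq:hess}, $\mathsf T\le\frac12$. Diagonalizing $\mathsf T_N$ gives
\[
E[e^{s(\mathsf R-E[\mathsf R])}]={\det}_2(1-s\mathsf T_N)^{-1/2}\longrightarrow{\det}_2(1-s\mathsf T)^{-1/2},\qquad s\in\{1,\tfrac32\}.
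\]
By~\eqref{eq:gamma} and the definition of $c_N$, $E[\mathsf R]$ converges to the argument of the exponential in~\eqref{eq:Cphi}. So $e^{\mathsf R}$ is uniformly integrable, and its mean converges to the product of the last two factors in~\eqref{eq:Cphi}.

\emph{Step 3: the endpoint.} We construct $\mathsf Y$ from the first $k_-$ pieces and independent randomness. These data determine $\mathsf R$ and $\mathfrak t$. Let $\delta_N\ge1/N$ tend to zero and strictly bound the error in~\eqref{eq:AT}. Let $T'$ be the time at which the clock passes $\mathfrak t-\delta_N$.

The walk time-changed by its clock has resolvent $\Pi$ at parameter one. It is therefore reversible for $\pi$, with spectral gap at least $c$ by~\eqref{eq:Doeblin}. On an overwhelming event determined by the above data, the clock has to advance by more than $N^{1/2}$ between the start of the window and $T'$. There, the conditional law of $X_{T'}$ is within $o(1)$ of $\pi$ in total variation.

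Under $\wt P_\pi$, with probability tending to one, the clock advances by $2\delta_N$ before the walk moves a distance $\delta_N^{1/4}N$. This holds because $v_N\ge cN^{-2}$ on $D_N$ and $\pi\le CN^{-3}$. By~\eqref{eq:AT}, we may thus replace $X_T$ by $X_{T'}$ in the expectation. Since $\varphi_N(y)\pi(1/\varphi_N)\to\varphi(0)\int v\varphi/I$, the proposition follows.
\end{proof}

\section{Upper bound}\label{sec:upper}

In this section $d\ge3$ is arbitrary, and we prove a variational upper bound with error $O(r_N)$ in the exponent. Let $G_z$, $z\in D_N$, be local functions with values in a fixed space $\R^l$, with $[G_z]\le C_0$ in each coordinate. Put
\[
\Psi(\ell)=N^{-2}\sum_{z\in D_N}G_z(\tau_z\ell),\qquad\Theta_\Psi(h)=N^{-2}\sum_{z\in D_N}e^{\sL_{\tau_zh}}G_z(0).
\]

\begin{prop}\label{prop:upper}
Let $\mathsf h:\R^l\to(-\infty,0]$ be concave and $C_0$-Lipschitz, and let $C_*>0$. There are $M$ and $C$, depending only on $d,D,B,l,C_0,C_*$, such that
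\[
E_y\big[e^{\mathsf h(\Psi(L))}\big]\le e^{Cr_N}\Big(e^{-C_*n}+\sup_he^{\mathsf h(\Theta_\Psi(h))-\cE(h)}\Big).
\]
The supremum is over all $h:\Z^d\to\mathbb C$ vanishing at infinity with $|h|\le M$ and $\cE(h)\le C_*n$.
\end{prop}

\begin{proof}
\emph{Step 1: visit counts.} We realize $X$ as the lazy chain $(Z_i)$ with kernel $1+\frac12\Delta_{\Z^d}$, run with holding times of mean $\frac12$. Given its numbers of visits $\sn$, the $L_x$ are independent Gamma variables. The functions $\bar G_z(\tau_z\sn)=E[G_z(\tau_zL)\,|\,\sn]$ are uniformly Lipschitz on $\mathbb N^B$. Let $\bar\Psi$ be the corresponding sum.

For scalar $G$ we have $|G(\ell)-G(\ell')|\le[G](2+|\ell-\ell'|_1)$. By symmetrization, the conditional log-Laplace transform of $G(\tau_zL)-\bar G(\tau_z\sn)$ at small $t$ is at most $Ct^2(1+|\tau_z\sn|_1)$. We bound $\mathsf h$ by a supporting affine function at $\bar\Psi(\sn)$. We then split $D_N$ into $|B|$ classes with conditionally independent terms and use H\"older's inequality. This gives
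\begin{equation}\label{eq:resample}
E_y[e^{\mathsf h(\Psi(L))}\,|\,\sn]\le\exp\Big(\mathsf h(\bar\Psi(\sn))+CN^{-4}\sum_{x\in U}(1+\sn_x)\Big).
\end{equation}
By~\eqref{eq:Kh}, the last term is at most $CN^{d-4}$ outside an event of probability $e^{-C_*n}$. As $\mathsf h\le0$, it remains to bound $E_y[e^{\mathsf h(\bar\Psi(\sn))}]$.

\emph{Step 2: the isomorphism.} The kernel $\mathsf c=g-\frac12\mathrm{Id}$ is positive definite on finite sets, since its Fourier transform is positive almost everywhere. Let $\psi$ be the circular complex Gaussian field on $U$ with $E[\psi_x\overline{\psi_{x'}}]=\mathsf c(x,x')$, and denote its law by $\mathbb G$. Given $\psi$, let $\sm_x$ be independent Poisson variables with means $2|\psi_x|^2$. For $s\in[0,1]^U$ and $\mathsf t=\mathrm{diag}(1-s)$, Gaussian integration gives
\[
E[s^{\sm}]=\det(1+2\mathsf c\mathsf t)^{-1},\qquad
2E[\psi_y\overline{\psi_{y'}}s^{\sm}]=E[s^{\sm}]\,\big((1+2\mathsf c\mathsf t)^{-1}2\mathsf c\big)(y,y').
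\]
We have $2\mathsf c(x,x')=\sum_{k\ge1}P_x[Z_k=x']$. Telescoping the product shows that the last factor equals $\sum_{k\ge1}E_y[\prod_{0<i<k}s_{Z_i};Z_k=y']$, with $s=1$ outside $U$. We compare coefficients and decompose according to the last visit to $U$, which takes place outside $D_N+B$. For $f\ge0$ depending on the coordinates in $D_N+B$, and $\sm$ independent of the walk, this yields
\begin{equation}\label{eq:iso}
E_y\otimes E\,[f(\sn-\one_{\{y\}}+\sm)]\le2\sum_{y'\in U}E[|\psi_y\psi_{y'}|f(\sm)].
\end{equation}

\emph{Step 3: deconvolution.} For $s\in[0,1]^B$, write the polynomial $\det(1+2\mathsf c_B\mathsf t)$ as $\sum_jd_js^j$. Define
\[
\wh G_z=\sum_jd_j\,\bar G_z(\cdot+j),
\]
and let $\wh\Psi$ be the corresponding sum. The functions $\wh G_z$ are uniformly Lipschitz. The polynomial is the reciprocal of the generating function of $\tau_z\sm$, so $E[\wh\Psi(\sn+\sm)]=\bar\Psi(\sn)$ for every fixed $\sn$.

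We claim that the variance of $\wh\Psi(\sn+\sm)$ is at most $Cr_N$, uniformly in $\sn$. The conditional variance given $\psi$ has mean $O(N^{d-4})$. The conditional mean is $N^{-2}$ times a sum of \emph{even} functions of the vectors $\tau_z\psi$, with bounded variances. The canonical correlations of $\tau_z\psi$ and $\tau_{z'}\psi$ are $O(g(z,z'))$. By the Hermite expansion, functions of these two vectors have correlation $O(g(z,z'))$, and even functions have correlation $O(g(z,z')^2)$. The claim follows from~\eqref{eq:gsq}. By Chebyshev's inequality,
\[
e^{\mathsf h(\bar\Psi(\sn))}\le e^{Cr_N}E\big[e^{\mathsf h(\wh\Psi(\sn-\one_{\{y\}}+\sm))}\big].
\]
We now apply~\eqref{eq:iso}. Since $E[\exp(cN^{-2}\|\psi\|_2^2)]\le e^{Cn}$, we can restrict to $\|\psi\|_2^2\le CN^d$ with an error at most $e^{-C_*n}$. Then we integrate out the Poisson variables exactly as in~\eqref{eq:resample}. It remains to bound
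\[
E\big[e^{\mathsf h(V(\psi))};\|\psi\|_2^2\le CN^d\big],\qquad V(\psi)=N^{-2}\sum_{z\in D_N}V_z(\tau_z\psi),\quad V_z(\tau_z\psi)=E[\wh G_z(\tau_z\sm)\,|\,\psi].
\]

We need two properties of $V$. A Poisson average of a Lipschitz function has bounded first derivatives in the parameters $t_x$. The derivatives of these in $t_{x'}$ are $O(t_{x'}^{-1/2})$. Hence
\begin{equation}\label{eq:Vbounds}
|\nabla_xV_z(\zeta)|\le C|\zeta_x|,\qquad|\nabla^2V_z(\zeta)|\le C(1+|\zeta|).
\end{equation}
Moreover, for every deterministic $h$,
\begin{equation}\label{eq:Vmean}
E[V(\psi+h)]=\Theta_\Psi(h).
\end{equation}
Indeed, both $E[V_z(\tau_z\psi+h)]$ and $e^{\sL_h}G_z(0)$, for $h\in\mathbb C^B$, are integrals of $G_z$ against finite signed measures. We compare their Laplace transforms at $a\in(0,\infty)^B$, viewed as a diagonal matrix. Gaussian integration with $s=2/(2+a)$ gives $\exp(-\la\bar h,(a^{-1}+g_B)^{-1}h\ra)$ for the first. The Laplace transforms of the measures $m_{x,x'}$, $x,x'\in B$, form the matrix $(g_B^{-1}+a)^{-1}$, and this gives the same value for the second.

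\emph{Step 4: partitioning.} Let $\delta>0$. Partition $U$ into boxes with sides between $\delta N$ and $2\delta N$, and let $\sB$ now denote averaging over these boxes. The event $\{\|\psi\|_2^2\le CN^d\}$ splits into at most $N^{C(\delta)}$ cells, on each of which $\sB\psi$ varies by at most $1$ in $\ell^2(U)$. Fix a cell, let $Z$ be the integral of $e^{\mathsf h(V)}$ over it, and let $\mathbb Q$ be the corresponding probability measure. With $\cH$ denoting relative entropy, concavity gives
\begin{equation}\label{eq:Gibbs}
\log Z\le\mathsf h(E_{\mathbb Q}[V])-\cH(\mathbb Q|\mathbb G).
\end{equation}
We may assume that $\cH(\mathbb Q|\mathbb G)\le C_*n$, since otherwise $Z\le e^{-C_*n}$.

We extend functions on $U$ harmonically, with limit zero at infinity. Then $\|f\|_*^2:=\la\bar f,\mathsf c_U^{-1}f\ra\ge\cE(f)$. Let $h=E_{\mathbb Q}[\psi]$. We have $\cH(\mathbb Q|\mathbb G)=\|h\|_*^2+\cH_0$, where $\cH_0$ is the entropy of $\mathbb Q$ relative to the translate of $\mathbb G$ by $h$. Talagrand's inequality~\cite{Ta} states that the squared quadratic Wasserstein distance to a standard Gaussian law is at most twice the relative entropy. We can therefore realize $\mathbb Q$ as the law of $h+\xi+\eta$, where
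\[
\xi\sim\mathbb G,\qquad E[\eta]=0,\qquad E\|\eta\|_*^2\le\cH_0.
\]
By the choice of the cell, $\|\sB\eta\|_2\le1+\|\sB\xi\|_2$, and $E\|\sB\xi\|_2^2\le C(\delta)N^2$. The Poincar\'e inequality in the boxes gives
\begin{equation}\label{eq:eta}
N^{-2}E\|\eta\|_{\ell^2(U)}^2\le C\delta^2\cH_0+C(\delta).
\end{equation}

\emph{Step 5: truncation.} For $a\ge1$, let $h^a$ be the pointwise projection of $h$ onto the disc of radius $a$, and put $f=h-h^a$. Then $\cE(h)\ge\cE(h^a)+\cE(f)$. By~\eqref{eq:Vbounds},
\[
E|V(h+\xi+\eta)-V(h^a+\xi+\eta)|\le C_1N^{-2}\big(a\|f\|_1+\|f\|_2^2+E\|\eta\|^2_{\ell^2(U)}\big).
\]
We show by De Giorgi's argument that, for some $a\le M$ with $M$ independent of $\delta$,
\begin{equation}\label{eq:DG}
C_0C_1N^{-2}(a\|f\|_1+\|f\|_2^2)\le\cE(f).
\end{equation}
Let $\theta(a)=N^{-d}|\{|h|>a\}|$. The Sobolev inequality on $\Z^d$ gives
\[
\theta\le Ca^{-2d/(d-2)},\qquad\|f\|_2^2\le CN^2\theta^{2/d}\cE(f),\qquad\|f\|_1^2\le CN^{d+2}\theta^{1+2/d}\cE(f).
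\]
For $a$ above a large constant $a_0$, the second term on the left of~\eqref{eq:DG} is at most $\frac12\cE(f)$. If~\eqref{eq:DG} fails for such an $a$, then $\mathsf y(a)=N^{-d}\|f\|_1$ satisfies $0<\mathsf y\le Ca\theta^{1+2/d}$. As $\mathsf y'=-\theta$ almost everywhere, this gives $(\mathsf y^{2/(d+2)})'\le-ca^{-d/(d+2)}$. Since $\mathsf y(a_0)\le C$, this cannot hold on all of $[a_0,M]$ if $M$ is large. This proves~\eqref{eq:DG}.

\emph{Step 6: Taylor expansion.} We expand $V(h^a+\xi+\eta)$ in $\eta$. Since $E[\eta]=0$, the gradient in the linear term can be centered. Its entries $\Xi_x$ are then centered local functions of $\xi$ with variance $O(N^{-4})$. By the correlation bound of Step~3 and~\eqref{eq:gsq}, the mean of the linear term is at most
\[
C\big(E\|\eta\|_*^2\big)^{1/2}\big(E\la\bar\Xi,g\Xi\ra\big)^{1/2}\le C(\cH_0r_N)^{1/2}.
\]
By~\eqref{eq:Vbounds}, the remainder is at most
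\[
CN^{-2}\sum_{z\in D_N}\Big(|\tau_z\eta|^2+|\tau_z\xi|\min\big(|\tau_z\eta|,|\tau_z\eta|^2\big)\Big).
\]
In the rest of the proof, norms are taken over $U$. On $\{\|\xi\|_d\le CN\}$, we use $|\tau_z\xi|\le\delta^{-1}+\delta|\tau_z\xi|^2$ and the H\"older and Sobolev inequalities. They bound the remainder by $C\delta^{-1}N^{-2}\|\eta\|_2^2+C\delta\cE(\eta)$. On the complement, the remainder is at most $CN^{-2}(\|\eta\|_2^2+\|\xi\|_2^2)$. The complement has probability at most $e^{-cN}$ by Gaussian concentration, because $E\|\xi\|_d\le CN$ and $\|\cdot\|_d\le CN^{1/2}\|\cdot\|_*$. By~\eqref{eq:eta}, the remainder has mean at most $C\delta\cH_0+C(\delta)$.

Inserting these bounds and~\eqref{eq:Vmean} into~\eqref{eq:Gibbs}, we arrive at
\[
\log Z\le\mathsf h(\Theta_\Psi(h^a))-\cE(h^a)-(1-C\delta)\cH_0+C(\cH_0r_N)^{1/2}+C(\delta).
\]
For a fixed small $\delta$, the last three terms add up to at most $Cr_N$. Summing over the cells completes the proof.
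\end{proof}

\section{Sharp asymptotics}\label{sec:main}

We now combine the local and global estimates, and then specialize to the cube.

\subsection{Proof of the main results}

\begin{theorem}\label{thm:high}
Let $d\ge4$, let $F$ satisfy~\eqref{eq:F}, and let $0<\nu<\sup\vartheta$. For every $y\in\Z^d$,
\[
\log P_y[\cA_N]=-IN^{d-2}+\max_{\varphi\in\cM}\lambda_\varphi\Sigma_N(\varphi)+o(N^{d-3}).
\]
\end{theorem}

\begin{proof}
For the lower bound, take a profile $\varphi\in\cM$ that attains the maximum. Put
\[
J=\bar n-\lambda\Theta(\varphi_N),\qquad f(\Lambda)=\lambda\Phi(\Lambda)-\la v_N,\Lambda\ra.
\]
Consider integers $k$ with $|k-\bar n|\le N^{d-3+1/8}$. By~\eqref{eq:mean} and~\eqref{eq:local},
\[
\wt E_\pi[f(L^k)]=\lambda\Theta\big((k/\bar n)^{1/2}\varphi_N\big)-k+O(r_N)=-J+O(N^{d-4+1/4}).
\]
We have $\sD_\ell f\prec1$, so Lemma~\ref{lem:conc} gives $f(L^k)-\wt E_\pi[f(L^k)]\prec n^{1/2}$. This is enough for $d\ge5$. For $d=4$, Lemma~\ref{lem:one}, ii), gives $\sD_\ell f=f_1+O_\prec(N^{-1})$, where
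\[
f_1(\Lambda)=\lambda N^{-2}\sum_{z\in D_N}\ell_z\big(F'(\tau_z\Lambda)-\vartheta'(\bu_z)\big).
\]
The conditional mean of $f_1$ is $\prec N^{-7/8}$ by~\eqref{eq:mean}, and $\sD_{\ell'}f_1\prec N^{-2}$ by~\eqref{eq:sparse} and Lemma~\ref{lem:one}, i). Two applications of Lemma~\ref{lem:conc} give $f(L^k)-\wt E_\pi[f(L^k)]\prec N^{1/8}$.

In all cases, on an overwhelming event, $|f(L^k)+J|\le b:=N^{d-3-1/4}$ for all these $k$. By~\eqref{eq:linear} and $J=\bar n+O(N^{d-3})$, on an overwhelming event one of them satisfies $J+b<\la v_N,L^k\ra\le J+2b$. For this $k$ we have $\Phi(L^k)>0$, and hence $A_T\le J+2b$. By~\eqref{eq:Girsanov}, $P_y[\cA_N]\ge ce^{-J-2b}$, and Lemma~\ref{lem:energy} gives the lower bound.

For the upper bound, apply Proposition~\ref{prop:upper} with $\Psi=\Phi$, $\mathsf h(t)=-Kt_-$ and $C_*=I+1$. In view of the lower bound, there are uniformly bounded functions $h_N$ with
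\[
\log P_y[\cA_N]\le-\cE(h_N)-K\Theta(h_N)_-+Cr_N.
\]
By Lemma~\ref{lem:discrete} and the lower bound, $\limsup(\sE(\wh h_N)+K\Gamma(\wh h_N)_-)\le I$. By Lemma~\ref{lem:var}, every subsequence has a further subsequence along which $\wh h_N$ converges to some $\varphi\in\cM$. Put $a=n\Gamma(\wh h_N)$. Lemma~\ref{lem:var}, ii), and Lemma~\ref{lem:discrete} give, for some $\lambda'=\lambda_\varphi+o(1)\in[0,K]$,
\begin{align*}
\cE(h_N)+K\Theta(h_N)_-&\ge nI+\lambda'a+K(a+\Sigma_N(\varphi))_--o(N^{d-3})\\
&\ge nI-\lambda'\Sigma_N(\varphi)-o(N^{d-3}).
\end{align*}
Since $r_N=o(N^{d-3})$, the theorem follows.
\end{proof}

For $d=3$ we use a classical consequence of the resolution of singularities, see~\cite[Chapter~7]{AGV} or~\cite[Theorem~2.10]{Lin}. Let $\Omega\subseteq\R^m$ be a finite union of closed cubes. Let $f\ge0$ be analytic near $\Omega$, with a non-empty zero set in $\Omega$ of measure zero, and let $\chi$ be smooth and positive. Then $\int_\Omega\chi e^{-Nf}$ has an asymptotic expansion in the functions $N^{-a}(\log N)^j$, where $a$ ranges over a discrete set of positive rationals and $j$ over $\{0,\dots,m-1\}$.

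\begin{theorem}\label{thm:three}
Let $d=3$, let $F$ satisfy~\eqref{eq:F}, and let $0<\nu<\sup\vartheta$. There are a rational $\alpha\ge0$, an integer $\varkappa\ge0$ and a finite non-zero measure $\varpi$ on $\cM$ such that, for every $y\in\Z^3$,
\[
P_y[\cA_N]\sim N^\alpha(\log N)^\varkappa\,e^{-IN}\int_\cM e^{\lambda_\varphi\Sigma_N(\varphi)}\,\varpi(\De\varphi).
\]
The integral stays between two positive constants. If $\vartheta$ is concave, then $\cM=\{\varphi\}$ and, with $\cC$ as in~\eqref{eq:C},
\[
P_y[\cA_N]\sim\cC\,e^{-IN+\lambda_\varphi\Sigma_N(\varphi)}.
\]
\end{theorem}

\begin{proof}
For $\beta\in\R^m$, let $Z_N(\beta)=E_y[e^{-\pen(L(T))};T<\infty]$. We apply Proposition~\ref{prop:upper} with $C_*=2I+2$, with $\Psi=(\Phi,\la v_N,\cdot\ra,Np)$, and with
\[
\mathsf h(t_1,t_2,t_3)=-K(t_1)_--j(t_2)_+-(1+j)N\mathsf k(t_3/N-\beta),\qquad j\in\{0,1\}.
\]
For $\beta\notin O$ we take $j=0$ and omit the second coordinate. For $G(\ell)=\ell_0$ one has $e^{\sL_h}G(0)=|h_0|^2$. With Lemma~\ref{lem:discrete}, this gives
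\[
\Theta_\Psi(h)=N\Big(\Gamma(\wh h),\int v\wh h^2,\sP\wh h^2\Big)+O(1),
\]
so the supremum in the proposition is controlled by~\eqref{eq:global}.

With conditional probability at least $\frac12$, the walk spends a time at most $CN^2$ in $U$ after $T$. In that case, the clock and the penalty change by $O(1)$ after $T$. We conclude that
\begin{gather}
Z_N(\beta)\le N^Ce^{-NI(\beta)}\quad(\beta\in O),\qquad Z_N(\beta)\le N^Ce^{-N(I+c)}\quad(\beta\notin O),\label{eq:first}\\
E_y[e^{-A_T-2\pen(L(T))};T<\infty]\le N^Ce^{-2NI(\beta)}\quad(\beta\in O).\label{eq:second}
\end{gather}
We express $Z_N(\beta)$ by~\eqref{eq:Girsanov}. By~\eqref{eq:second}, the integrand has second moment at most $N^Ce^{-2NI(\beta)}$ under $\wt P_y$. By the Cauchy--Schwarz inequality, the complement of an overwhelming event contributes $o(e^{-NI(\beta)})$. So Proposition~\ref{prop:local} yields, under~\eqref{eq:ON},
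\begin{equation}\label{eq:Z}
Z_N(\beta_N)\sim\cC(\varphi_*)\exp\big(-NI(\beta_N)+\lambda_{\varphi_*}\Sigma_N(\varphi_*)\big).
\end{equation}
If $\vartheta$ is concave, then $m=0$ and $Z_N=P_y[\cA_N]$, and we are done.

In general, Fubini's theorem gives
\[
P_y[\cA_N]=\Big(\int e^{-N\mathsf k(b)}\,\De b\Big)^{-1}\int Z_N(\beta)\,\De\beta,
\]
and the first factor is equivalent to a constant times $N^{m/2}$. By~\eqref{eq:Kh}, $|p(L(T))|\le C$ outside an event of probability $e^{-(I+1)N}$. So the values of $\beta$ outside a large ball contribute $O(e^{-(I+c)N})$. By~\eqref{eq:first}, the other values outside $O_N$ contribute $e^{-IN}$ times a super-polynomially small factor.

Let $\Omega\subseteq O$ be a finite union of closed cubes containing $\cZ$ in its interior. The function $I(\beta)-I$ is analytic on $O$. Its zero set $\cZ$ is compact, so it contains no component of $O$ and has measure zero. Since $I(\beta)-I\le K_0\,\mathrm{dist}(\beta,\cZ)^2$, the integral of $e^{-N(I(\beta)-I)}$ over $\Omega$ is at least $cN^{-m/2}$. Its expansion therefore has a first non-zero term, a multiple of $N^{-a}(\log N)^\varkappa$ with $a\le m/2$. For every smooth positive amplitude the integral has the same order, so its ratio to this term converges. Thus the measures
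\[
N^a(\log N)^{-\varkappa}e^{-N(I(\beta)-I)}\one_\Omega(\beta)\,\De\beta
\]
converge weakly to a finite non-zero measure on $\cZ$.

By~\eqref{eq:equi}, every subsequence has a further subsequence along which $\lambda_\varphi\Sigma_N(\varphi)$ converges uniformly on $\cM$ to a continuous function. Along it, we integrate~\eqref{eq:Z} against these measures. The theorem follows with $\alpha=m/2-a$. Up to a constant factor, $\varpi$ is $\cC(\cdot)$ times the image of the limit measure under $\beta\mapsto\varphi_\beta$.
\end{proof}

\subsection{Applications}
For the cube, the boundary term can be computed. The symmetry assumed below holds whenever $\mathfrak r=0$, and for the three examples in~\cite[(1.3)]{CN}.

\begin{corollary}\label{cor:cube}
Let $D=[-1,1]^d$, and let $F$ be invariant under the reflection $x\mapsto-x$ of $B$. If $d\ge4$, then
\[
\log P_y[\cA_N]=-I\big(N+\tfrac12\big)^{d-2}+o(N^{d-3}).
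\]
If $d=3$, then $P_y[\cA_N]\sim\varpi(\cM)N^\alpha(\log N)^\varkappa e^{-(N+\frac12)I}$. In particular, \eqref{eq:cover} holds.
\end{corollary}

\begin{proof}
By symmetry, $\vartheta_x=\vartheta_{-x}$. The cells centered at the points of $D_N/N$ tile $tD$, where $t=1+\frac1{2N}$. By~\eqref{eq:reg} and the midpoint rule,
\[
\Sigma_N(\varphi)=nt^d\,\Gamma(\varphi(t\,\cdot))+O(N^{d-7/2}).
\]
We have $\sE(\varphi(t\,\cdot))=t^{2-d}I$ for all $t>0$. Applying Lemma~\ref{lem:var}, ii), as $t\to1$ from both sides, we find that $\lambda_\varphi\Gamma(\varphi(t\,\cdot))$ has derivative $(2-d)I$ at $t=1$. Hence
\[
\lambda_\varphi\Sigma_N(\varphi)=-\tfrac{d-2}2\,IN^{d-3}+o(N^{d-3}),
\]
uniformly on $\cM$ by~\eqref{eq:reg}. For the covering event, $\vartheta(u)=1-e^{-u/g(0,0)}$ is concave.
\end{proof}

\begin{remark}
The corollary shows that the correction of order $N^{d-3}$ in Theorem~\ref{thm:high} does not vanish in general. Two questions remain open. For $d\ge4$ we do not obtain an equivalent of $P_y[\cA_N]$, which would require the terms of order $r_N$. For $d=3$ and non-concave $\vartheta$, the exponents $\alpha$ and $\varkappa$ are determined by the singularities of $I(\cdot)$ along $\cZ$, and we do not decide which values occur.
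\end{remark}

\end{document}
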